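\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{mainproposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Stability and area minimization of hypercones]{Stability with a logarithmic margin implies area minimization for embedded minimal hypercones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An area-minimizing hypercone is stable, and the converse is false. We prove that the converse holds up to a logarithm of the dimension. If the cone over a closed embedded minimal hypersurface of $\Sph^k$ satisfies the stability inequality with $|A|^2$ replaced by $C_0(\log k)|A|^2$, where $C_0$ is an absolute constant, then it is strictly area minimizing. Nothing is assumed about its pointwise curvature, normal radius, density or symmetry. The proof uses a rolling theorem with variable radius and an $\eps$-regularity theorem whose constants do not depend on the dimension. As an application we obtain an integral curvature criterion for area minimization.
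\end{abstract}
\maketitle

\section{Introduction}

Throughout, $k\ge3$ and $\Sigma^{k-1}\subset\Sph^k$ is a smooth closed embedded minimal hypersurface other than an equator. Its cone is $C(\Sigma)\subset\R^{k+1}$, and $M=C(\Sigma)\setminus\{0\}$ is the regular part. The cone is \emph{area minimizing} if no compactly supported integral current with boundary $\Sigma$ has less mass than $C(\Sigma)\cap B_1$. Following Hardt and Simon \cite{HS85}, it is \emph{strictly} area minimizing if, in addition, competitors that avoid $B_\delta$ have excess mass at least $\theta\delta^k$, for some $\theta>0$ and all $\delta\in(0,1)$.

Such cones are the models for singularities of area-minimizing hypersurfaces, and one would like to recognize them. The basic necessary condition is stability \cite{Simons68}, which is a linear eigenvalue condition on $\Sigma$. Stability gives only local information. A strictly stable hypersurface minimizes in a thin neighborhood of itself \cite{White94}, but the cone over $\Sph^1\times\Sph^5$ is strictly stable and does not minimize \cite{Lin87,Lawlor91}.

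The general sufficient condition is Lawlor's curvature criterion \cite{Lawlor91}, which asks for pointwise control of the curvature and of the normal radius. Cui \cite{Cui26} removed the condition on the normal radius by means of Howard's rolling theorem \cite{Howard99}. He showed that $\max_\Sigma|A|^2\le 11k^2/72$ suffices for $k\ge24$, and applied this to the topologically trivial cones of Hsiang and Sterling \cite{HsiangSterling86}. Zhang \cite{Zhang26} has since obtained many more examples from Cui's criterion. Niu \cite{Niu26} studies strict stability and strict minimality of cones that are already known to minimize. Here we ask how far the linear condition is from being sufficient by itself.

Let $\nu$ be a unit normal along $M$ and $A=-\nabla\nu$. Define the \emph{stability constant} and the density by
\begin{equation}\label{eq:Lambda}
 \Lambda=\Lambda(\Sigma)=\inf_{f\in C_c^\infty(M)}\frac{\int_M|\nabla f|^2}{\int_M|A|^2f^2},
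 \qquad \Theta=\frac{|\Sigma|}{|\Sph^{k-1}|}.
\end{equation}
Stability means $\Lambda\ge1$. By separation of variables, $\Lambda$ is the largest number such that
\begin{equation}\label{eq:link}
 \Lambda\int_\Sigma|A|^2f^2\le\int_\Sigma|\nabla f|^2+\frac{(k-2)^2}4\int_\Sigma f^2
 \qquad(f\in H^1(\Sigma)).
\end{equation}
Quadratic cones have $\Lambda=(k-2)^2/(4k-4)$, and the cones treated in \cite{Cui26} also have $\Lambda$ of order $k$.

\begin{maintheorem}[Stability implies minimality]\label{thm:A}
There is an absolute constant $C_0$ such that, in every dimension, the inequality
\[
 \Lambda(\Sigma)\ge C_0\log k
\]
implies that $C(\Sigma)$ is strictly area minimizing.
\end{maintheorem}

Thus a single linear quantity decides area minimization, except when it lies between $1$ and $C_0\log k$. Some margin is necessary, since $\Sph^1\times\Sph^5$ has $\Lambda=25/24$. Embeddedness is also necessary. Otsuki's immersed hypersurfaces \cite{Otsuki70} close to $\Sph^1\times\Sph^{k-2}$ have $\Lambda$ of order $k$, and their cones have self-intersections.

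The hypothesis gives no evident bound for $\max_\Sigma|A|$, so the tube in which we compare areas must have variable width. We control this width by two propositions. Put
\[
 \mu(x)=\sup_{y\in M\setminus\{x\}}\frac{2|\ip{y-x}{\nu(x)}|}{|y-x|^2}.
\]
The two open balls of radius $1/\mu(x)$ tangent to $M$ at $x$ are disjoint from the cone.

\begin{mainproposition}[A rolling theorem with variable radius]\label{prop:rolling}
There is an absolute constant $q_0$ with the following property. Let $U\in C^2(M)$ be positive and homogeneous of degree $-1$. If $U\ge|A|$ and $U^q$ is superharmonic for some $q\ge q_0$, then $\mu\le4U$.
\end{mainproposition}

For $x,z\in\R^{k+1}$ and $s>0$, write
\[
 G_s(z)=(4\pi s)^{-k/2}e^{-|z|^2/4s},\qquad
 G_s*f(x)=\int_MG_s(x-y)f(y)\dd y,\qquad N(x,s)=G_s*1(x).
\]

\begin{mainproposition}[Dimension-free regularity]\label{prop:eps}
There are absolute constants $\eps\in(0,1)$, $C_1\ge1$ and $k_0$ such that, for $k\ge k_0$, we have $\Theta>1+\eps$ and
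\[
 x\in M,\quad N(x,s)\le1+\eps\quad\Longrightarrow\quad |A(x)|+\mu(x)\le C_1s^{-1/2}.
\]
\end{mainproposition}

With constants depending on $k$, this is a form of the theorems of Allard \cite{Allard72} and White \cite{White05}. Neither proposition assumes stability.

As an application, the maximum of the curvature in Lawlor's criterion can be replaced by an integral.

\begin{maintheorem}[An integral curvature criterion]\label{thm:B}
The cone $C(\Sigma)$ is strictly area minimizing whenever
\[
 \Bigl(\frac1{|\Sph^{k-1}|}\int_\Sigma|A|^k\Bigr)^{2/k}\le\frac{(k-2)^2}{4C_0\log k}.
\]
\end{maintheorem}

\begin{remark}[Scope]
The constant $C_0$ is effective but large, so the theorems have content only in high dimensions. They do not contain the explicit pointwise criteria of \cite{Lawlor91,Cui26}. We do not know whether the factor $\log k$ can be removed, and we do not treat singular links.
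\end{remark}

Section~\ref{sec:rolling} proves Proposition~\ref{prop:rolling}, and Section~\ref{sec:gauss} proves Proposition~\ref{prop:eps}. Theorem~\ref{thm:A} is proved in Section~\ref{sec:criterion} and Theorem~\ref{thm:B} in Section~\ref{sec:applications}. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. We write $\nabla,\Delta$ for derivatives on $M$ and $D$ for the Euclidean gradient.

\section{Normal radii and the rolling theorem}\label{sec:rolling}

By Frankel's theorem \cite{Frankel66}, $\Sigma$ is connected. Hence the cone separates $\R^{k+1}$ into two domains $\Omega_\pm$, and we let $\nu$ point into $\Omega_+$. The coordinate functions are harmonic on $M$. We also use $\Delta\nu=-|A|^2\nu$ and Simons' inequality \cite{Simons68}
\begin{equation}\label{eq:simons}
 \Delta|A|^\gamma\ge-\gamma|A|^{\gamma+2}\qquad(\gamma\ge2).
\end{equation}
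On the link, Simons' identity reads $\int_\Sigma|\nabla A|^2=\int_\Sigma|A|^4-(k-1)\int_\Sigma|A|^2$. Together with the choice $f=|A|$ in \eqref{eq:link}, it gives
\begin{equation}\label{eq:upper}
 \max_\Sigma|A|^2\ge k-1,\qquad\text{and}\qquad \Lambda\le\frac{(k-2)^2}{4(k-1)}<\frac k4\quad\text{if }\Lambda\ge1 .
\end{equation}

\subsection{A two-point maximum principle}
The method is that of Andrews \cite{Andrews12} and Brendle \cite{Brendle13}. Their two-point function measures inscribed balls, and it produces a term $|A|^2$ whose sign is unfavorable here. We therefore modify the ball near the point opposite to $x$. There the computation becomes that of Frankel and Howard; compare also Neel's coupling \cite{Neel09}.

\begin{proof}[Proof of Proposition~\ref{prop:rolling}]
Fix a smooth nondecreasing function $\chi$ on $(0,1]$ such that $\chi(\alpha)=\alpha$ for $\alpha\le\frac12$, $\chi(\alpha)\le\alpha$ everywhere, and $\chi$ is constant on $[\frac34,1]$. Then $\chi(\alpha)\ge\alpha/2$. The function $\psi=\log\chi$ satisfies $0\le\psi'\le C/\alpha$ and $|\psi''|\le C/\alpha^2$. For $x,y\in M$ put
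\[
 z=y-x,\qquad d=|z|,\qquad h=\ip z{\nu(x)},\qquad\alpha=h/d,
\]
and, when $h>0$, put $\Phi(x,y)=d/\chi(\alpha)$. We claim that $U(x)\Phi(x,y)\ge1$. This gives $2h/d^2\le4U(x)$, and the same argument for $-\nu$ finishes the proof.

\emph{Step 1: a minimizing pair.}
Suppose that $\inf U\Phi<1$. By homogeneity, take a minimizing sequence with $x\in\Sigma$. Since $\Phi\ge d$, the points $y$ stay bounded. Since $\Phi\ge d^2/h$, we have $\liminf U\Phi\ge2$ along any sequence with $d\to0$. Thus $d$ and $h$ are bounded below. As $\ip x{\nu(x)}=0$, the points $y$ stay away from the vertex. So the infimum over $M\times M$ is attained at some pair $(x,y)$, and there
\begin{equation}\label{eq:smallA}
 |A(x)|\,d\le U(x)d<\chi(\alpha)\le\alpha .
\end{equation}

Write $\nu=\nu(x)$. Choose an orthonormal basis $e_1,\dots,e_k$ of $T_xM$ with $\hat z:=z/d=\alpha\nu+\sqrt{1-\alpha^2}\,e_1$. The nonzero vector
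\[
 d\,D_y\log\Phi=(1+\alpha\psi')\hat z-\psi'\nu
\]
is normal to $M$ at $y$. Hence $T_yM$ has an orthonormal basis $f_1,\dots,f_k$ with $f_i=e_i$ for $i\ge2$, $f_1\in\operatorname{span}(\nu,e_1)$ and $\ip{f_1}{e_1}\ge0$. Put $v=f_1-e_1$. If $\alpha\le\frac12$, the normal vector above is $2\hat z-\nu/\alpha$, and the sine of the angle between the two tangent planes is at most $2\alpha$. In all cases it follows that $|v|\le3\alpha$.

\emph{Step 2: second variations.}
For each $i$, move $x$ and $y$ along the geodesics with velocities $e_i$ and $f_i$, and denote derivatives by primes. By minimality, $\sum_iz_i''=0$ and $\sum_i\nu_i''=-|A|^2\nu$. Also $z_1'=v$ and $z_i'=0$ for $i\ge2$. Therefore
\begin{gather*}
 d_i'=\ip{z_i'}{\hat z},\qquad\sum_id_i''=\frac{|v|^2-\ip v{\hat z}^2}d,\\
 h_i'=\ip{z_i'}\nu-\ip z{Ae_i},\qquad\sum_ih_i''=-2\ip v{Ae_1}-|A|^2h .
\end{gather*}
By \eqref{eq:smallA} and $|v|\le3\alpha$, we get $\sum(\alpha_i')^2\le C\alpha^2/d^2$ and $|\sum\alpha_i''|\le C\alpha/d^2$. Hence $\sum_i(\log\Phi)_i''\le C/d^2$. On the other hand, since $(x,y)$ is a minimum and $U^q$ is superharmonic,
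\begin{equation}\label{eq:min}
 \sum_i(\log\Phi)_i''\ge-\Delta\log U\ge q|\nabla\log U|^2>0 .
\end{equation}
The last inequality holds because the radial derivative of $U$ does not vanish.

\emph{Step 3: the contradiction.}
If $\alpha\ge\frac34$, then $\psi'=\psi''=0$ and $f_1\perp z$. In this case $|v|^2=2(1-\alpha)$ and $\ip v{\hat z}^2=1-\alpha^2$, so
\[
 \sum_i(\log\Phi)_i''=\frac{|v|^2-2\ip v{\hat z}^2}{d^2}=-\frac{2\alpha(1-\alpha)}{d^2}\le0,
\]
contrary to \eqref{eq:min}. If $\alpha<\frac34$, differentiate in $x$ alone, in the direction $e_1$. By \eqref{eq:smallA},
\[
 \partial_{e_1}\log U=-\partial_{e_1}\log\Phi
 =\sqrt{1-\alpha^2}\,\Bigl(\frac1d+\psi'\Bigl(\frac\alpha d-\ip{Ae_1}{e_1}\Bigr)\Bigr)\ge\frac1{2d}.
\]
Now \eqref{eq:min} gives $q\le4C$, which is false if $q_0$ is large.
\end{proof}

\subsection{The volume of a tube}
For $b>0$ put
\[
 \omega(b)=(4\pi)^{-1/2}\int_{|t|<1/(4b)}(1-b^2t^2)e^{-t^2/4}\dd t .
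\]
Then $\omega(b)\to1$ as $b\to0$, and $\omega(b)\ge c/b$ for $b\ge1$.

\begin{lemma}\label{lem:tube}
If $U$ is as in Proposition~\ref{prop:rolling}, then for all $x\in\R^{k+1}$ and $a,s>0$,
\[
 G_s*\one_{\{U\le a\}}(x)\le1/\omega(a\sqrt s).
\]
\end{lemma}

\begin{proof}
If $U(y)\le a$ and $|t|<1/(4a)$, then $y$ is the unique point of the cone nearest to $y+t\nu(y)$. So the map $(y,t)\mapsto y+t\nu(y)$ is injective on this set. Since $\operatorname{tr}A=0$, its Jacobian satisfies
\begin{equation}\label{eq:det}
 \det(I-tA)\ge e^{-t^2|A|^2}\ge1-t^2|A|^2\qquad(|t||A|\le\tfrac12).
\end{equation}
The heat kernel of $\R^{k+1}$ centered at $x$ has mass one. Its value at $y+t\nu(y)$ is
\[
 G_s(x-y)\,(4\pi s)^{-1/2}e^{-t^2/4s}\,e^{-t\ip{y-x}{\nu(y)}/2s}.
\]
Integrate over the tube, pair $t$ with $-t$, and use $\cosh\ge1$.
\end{proof}

\section{Gaussian densities and the regularity scale}\label{sec:gauss}

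\subsection{Gaussian identities}
For fixed $y\in\R^{k+1}$, minimality gives the identity behind the monotonicity formula \cite{CLY84,Huisken90}:
\begin{equation}\label{eq:heat}
 (\partial_s-\Delta)G_s(x-y)=\frac{\ip{x-y}{\nu(x)}^2}{4s^2}\,G_s(x-y),\qquad x\in M.
\end{equation}
The integral over $M$ of a tangential gradient vanishes. So if $g$ is smooth on $\R^{k+1}$ and $g,Dg$ are bounded, then
\begin{equation}\label{eq:grad}
 D(G_s*g)(x)=\int_MG_s(x-y)\Bigl(\nabla g(y)+g(y)\frac{\ip{y-x}{\nu(y)}}{2s}\nu(y)\Bigr)\dd y .
\end{equation}
The vertex does not contribute to these integrations by parts.

\begin{lemma}\label{lem:gauss}
Let $x,x'\in\R^{k+1}$, let $e$ be a unit vector, and let $1\le m\le k$.
\begin{enumerate}
\item[(i)] $N(x,\cdot)$ is nondecreasing and $N(x,s)\le\Theta=N(0,s)$. As $s\to0$, $N(\cdot,s)\to1$ uniformly on $\Sigma$.
\item[(ii)] $|DN|^2\le N\partial_sN$. Consequently $N(x',s')\le N(x,s)\,e^{|x-x'|^2/4(s-s')}$ for $s'<s$.
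\item[(iii)] $\int_MG_s(x-y)e^{\lambda\ip{y-x}e}\dd y=e^{\lambda^2s}N(x+2\lambda se,s)$. Moreover,
\begin{align*}
 \int_MG_s(x-y)|\ip{y-x}e|^m\dd y&\le2\Theta(ms)^{m/2},\\
 \int_MG_s(x-y)|y-x|^m\dd y&\le\Theta(4ks)^{m/2}.
\end{align*}
\item[(iv)] $G_s*(G_\sigma*V)\le\Theta\,G_{s+\sigma}*V$ for $V\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:heat}, $\partial_sN=\int_MG_s\ip{y-x}{\nu(y)}^2/4s^2$. Also $N(x,s)=N(x/\sqrt s,1)\to\Theta$ as $s\to\infty$. This proves (i), the limit $s\to0$ being standard. The first part of (ii) follows from \eqref{eq:grad} and the Cauchy--Schwarz inequality. Integrating it along a segment, as in \cite{LiYau86}, gives the second part.

The identity in (iii) comes from completing the square. For the first bound, use it together with $|l|^m\le(m/e\lambda)^m(e^{\lambda l}+e^{-\lambda l})$ and $\lambda=\sqrt{m/s}$. For the second, put $\vartheta=m/2k$ and use
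\[
 |z|^m\le(4ks/e)^{m/2}e^{\vartheta|z|^2/4s},\qquad
 e^{\vartheta|z|^2/4s}G_s(z)=(1-\vartheta)^{-k/2}G_{s/(1-\vartheta)}(z).
\]
Finally, $G_s(x-y)G_\sigma(y-z)=G_{s+\sigma}(x-z)\,G_{s\sigma/(s+\sigma)}(y-w)$ for a point $w$ depending on $x,z,s,\sigma$. Integration in $y$ gives (iv).
\end{proof}

Let $B_t$ be the diffusion on $M$ with generator $\Delta$. Its radial part is a Bessel process of dimension $k$, so it never reaches the vertex or infinity. By \eqref{eq:heat},
\begin{equation}\label{eq:CLY}
 \E_xf(B_t)\le G_t*f(x)\qquad(f\ge0),
\end{equation}
which is the comparison of Cheng, Li and Yau \cite{CLY84}. On $M$ we also have
\begin{equation}\label{eq:defect}
 (\partial_s-\Delta)N=X,\qquad X(x,s):=\int_MG_s(x-y)\frac{\ip{y-x}{\nu(x)}^2}{4s^2}\dd y\ge0.
\end{equation}
With Lemma~\ref{lem:gauss}(ii), this gives $(\lambda\partial_s-\Delta)N^\lambda\ge0$ for $\lambda\ge1$. Hence
\begin{equation}\label{eq:super}
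 N(B_t,s-\lambda t)^\lambda\ \text{ is a supermartingale for }0\le t<s/\lambda .
\end{equation}

\subsection{Curvature forces density}
Set $\eta=1/3200$.

\begin{lemma}\label{lem:persist}
Let $x\in M$ and $|A(x)|=1/\tau>0$. Let $T$ be the first time at which $|A(B_t)|=4/\tau$. If $\Prob_x(T\le\tau^2)\le\eta$, then $N(x,\tau^2)\ge1+\eta$.
\end{lemma}

\begin{proof}
Scale so that $\tau=1$, and put $t_0=1/100$. Before time $T$ we have $\Delta|A|^2\ge-32|A|^2$ by \eqref{eq:simons}. So, for $t\le t_0$,
\[
 \E\bigl[|A(B_t)|^2;\,t<T\bigr]\ge e^{-32t}-16\eta\ge\tfrac12 .
\]
For a unit vector $e$,
\[
 \Delta(1-\ip\nu e^2)\ge2|A|^2-4|A|^2(1-\ip\nu e^2).
\]
Fix $t$ and apply this after time $t$, with $e=\nu(B_t)$. The function
\[
 \beta(t')=\E\bigl[1-\ip{\nu(B_{t'\wedge T})}{\nu(B_t)}^2;\,t<T\bigr],\qquad t\le t'\le t_0,
\]
satisfies $\beta(t)=0$ and $\beta'\ge1-64\beta$. Thus $\beta(t')\ge(t'-t)/2$. Removing the stopping time costs at most $\eta$. Since linear functions are harmonic,
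\begin{align*}
 \E\ip{B_{t_0}-B_t}{\nu(B_t)}^2
 &=2\int_t^{t_0}\E\bigl[1-\ip{\nu(B_{t'})}{\nu(B_t)}^2\bigr]\dd t'\\
 &\ge\tfrac12(t_0-t)^2-2\eta(t_0-t).
\end{align*}
By \eqref{eq:CLY} and the Markov property, $\E X(B_t,t_0-t)\ge\frac18-\eta/t_0=\frac3{32}$ for $t\le t_0/2$. It\^o's formula and \eqref{eq:defect} now give
\[
 N(x,1)\ge N(x,t_0)\ge\E N(B_{t_0/2},t_0/2)+\int_0^{t_0/2}\E X(B_t,t_0-t)\dd t\ge1+\eta .\qedhere
\]
\end{proof}

Apply the lemma at a point $x\in\Sigma$ where $|A|$ is largest on $\Sigma$. Then $\tau^2\le1/(k-1)$ by \eqref{eq:upper}. To reach curvature $4/\tau$, the martingale $\ip{B_t}x$ must fall from $1$ to $\frac14$. By Doob's inequality, this happens before time $\tau^2$ with probability at most $4/(k-1)$. Therefore
\begin{equation}\label{eq:gap}
 \Theta\ge1+\eta\qquad\text{for }k\ge k_0:=12801 .
\end{equation}
We assume $k\ge k_0$ for the rest of this section. Fix $\eps_1>0$ with $(1+\eps_1)e^{2\eps_1}<1+\eta$.

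\begin{lemma}\label{lem:curv}
If $x\in M$ and $N(x,s)\le1+\eps_1$, then $|A(x)|\le Cs^{-1/2}$.
\end{lemma}

\begin{proof}
Suppose that $\tau_0=1/|A(x)|$ is much smaller than $\sqrt s$. Put
\[
 \tau_j=4^{-j}\tau_0,\qquad\lambda_j=2^j\eps_1^{-1}\log(1/\eta),\qquad s_0=s,\qquad s_{j+1}=s_j-\lambda_j\tau_j^2 .
\]
If $\tau_0^2/s$ is below an absolute constant, then $s_j\ge s/2\ge\tau_j^2$ for all $j$. Starting from $x_0=x$, we construct points $x_j\in M$ with
\[
 |A(x_j)|=1/\tau_j,\qquad N(x_{j+1},s_{j+1})\le e^{2^{-j}\eps_1}N(x_j,s_j).
\]
At each stage $N(x_j,s_j)\le(1+\eps_1)e^{2\eps_1}<1+\eta$. By Lemma~\ref{lem:persist}, the diffusion from $x_j$ reaches curvature $4/\tau_j$ at a time $T\le\tau_j^2$ with probability greater than $\eta$. By \eqref{eq:super} and the maximal inequality,
\[
 \Prob\Bigl(\sup_{t\le\tau_j^2}N(B_t,s_j-\lambda_jt)\ge e^{2^{-j}\eps_1}N(x_j,s_j)\Bigr)\le e^{-\lambda_j2^{-j}\eps_1}=\eta .
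\]
So some path belongs to the first event and not to the second. Take $x_{j+1}=B_T$ on such a path, and use the monotonicity of $N$ in $s$.

Since $|A(x_j)|\to\infty$, the points $x_j$ tend to the vertex. Hence $\Theta=N(0,s/2)\le(1+\eps_1)e^{2\eps_1}$, contrary to \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eps}]
Take $\eps=\eps_1/40$. In view of \eqref{eq:gap} and Lemma~\ref{lem:curv}, it remains to bound $\mu(x)$.

\emph{Step 1: nearby normals are close.}
If $|y-x|^2\le\eps s$, then $N(y,s/2)\le1+2\eps$ by Lemma~\ref{lem:gauss}(ii). In particular $y\ne0$. Suppose also that $y\in M$, and start the diffusion at $y$. The process $N(B_t,s/2-t)-1$ is a nonnegative supermartingale. So, with probability at least $0.95$, we have $N(B_t,s/4)\le1+\eps_1$ for all $t\le s/4$, and hence $|A(B_t)|\le Cs^{-1/2}$.

Stop the process when this curvature bound fails, and use $\Delta\nu=-|A|^2\nu$. We find that $\Prob_y(|\nu(B_t)-\nu(y)|\ge\frac12)\le0.1$ for $t=\gamma s$, where $\gamma>0$ is a small absolute constant. By \eqref{eq:CLY}, the set $Y_y=\{z\in M:|\nu(z)-\nu(y)|<\frac12\}$ satisfies $G_t*\one_{Y_y}(y)\ge0.9$.

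The Cauchy--Schwarz inequality gives
\[
 \bigl(G_t*\one_{Y_y}(y)\bigr)^2\le e^{|x-y|^2/2t}\,N(2y-x,t)\;G_t*\one_{Y_y}(x).
\]
Let $\ell=\gamma'\sqrt s$, where $\gamma'>0$ is another small absolute constant. For $y\in M\cap B_\ell(x)$, Lemma~\ref{lem:gauss}(ii) bounds the product of the first two factors by $1.1$. Thus $G_t*\one_{Y_y}(x)\ge0.7$. Since $N(x,t)<1.4$, the sets $Y_x$ and $Y_y$ meet. It follows that $\ip{\nu(y)}{\nu(x)}>\frac12$ on $M\cap B_\ell(x)$. By Lemma~\ref{lem:curv}, we may also arrange that $|A|\le1/\ell$ there.

\emph{Step 2: there is only one sheet.}
A chord of $B_\ell(x)$ in the direction $\nu(x)$ can cross $M$ only from $\Omega_-$ to $\Omega_+$. So it meets $M$ at most once. The sheet through $x$ contains a graph over the disk of radius $\ell/8$ in $T_xM$, whose height at $\xi$ is at most $|\xi|^2/\ell$. Therefore every point of $M\cap B_{\ell/8}(x)$ lies on this graph. Points outside $B_{\ell/8}(x)$ contribute at most $16/\ell$ to the supremum defining $\mu(x)$. Hence $\mu(x)\le16/\ell$.
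\end{proof}

\subsection{The regularity scale}
For $x,y\in M$ define
\[
 R(y)=\sup\{\sqrt s:N(y,s)\le1+\eps\},\qquad r(x)=\inf_{y\in M}\bigl(R(y)+|x-y|\bigr).
\]
By Lemma~\ref{lem:gauss}(i) and $\Theta>1+\eps$, the function $r$ is positive and finite. It is $1$-Lipschitz and homogeneous of degree one. Since $r\le R$,
\begin{equation}\label{eq:r1}
 N(x,r(x)^2)\le1+\eps,\qquad|A|+\mu\le C_1/r .
\end{equation}
Conversely, suppose that $N(x,s)\le1+\eps/4$. Then Lemma~\ref{lem:gauss}(ii) gives $N(y,s/2)\le1+\eps$ whenever $|y-x|^2\le\eps s/2$. Thus
\begin{equation}\label{eq:r2}
 N(x,s)\le1+\eps/4\quad\Longrightarrow\quad r(x)\ge\sqrt{\eps s/2}.
\end{equation}

\section{The comparison argument}\label{sec:criterion}

\subsection{Lawlor's criterion in a tube of variable width}
Lawlor's calibration carries flux along the rays of the cone. In the following version, an $L^1$ Hardy inequality takes the place of the radial field.

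\begin{lemma}\label{lem:criterion}
Let $\rho>0$ be a $1$-Lipschitz function on $M$, homogeneous of degree one, with $\rho(|A|+\mu)\le\frac12$. Suppose that
\begin{equation}\label{eq:hardy}
 \int_M\rho|\nabla f|\ge7\int_M|f|
\end{equation}
for every compactly supported Lipschitz function $f$ on $M$. Then $C(\Sigma)$ is strictly area minimizing.
\end{lemma}

\begin{proof}
Let $\phi\ge0$ be smooth and compactly supported in $\R^{k+1}\setminus\{0\}$. The map $(y,\tau)\mapsto y+\tau\rho(y)\nu(y)$ is injective from $M\times(0,1)$ into $\Omega_+$. By \eqref{eq:det}, its Jacobian is at least $(1-\tau^2/4)\rho$. Put $f_\tau(y)=\phi(y+\tau\rho(y)\nu(y))$. At this point of the tube, split $D\phi=P+\phi_\nu\nu(y)$ with $P\in T_yM$. Then
\[
 \partial_\tau f_\tau=\rho\phi_\nu,\qquad
 |\nabla f_\tau|=|(I-\tau\rho A)P+\tau\phi_\nu\nabla\rho|\le\tfrac32\bigl(|P|+\tau|\phi_\nu|\bigr).
\]
Since $(1-\tau^2/2)^2+\tau^2/4\le(1-\tau^2/4)^2$, we have
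\[
 \Bigl(1-\frac{\tau^2}4\Bigr)|D\phi|\ge\Bigl(1-\frac{\tau^2}2\Bigr)|\phi_\nu|+\frac\tau2|P|
 \ge-(1-\tau^2)\phi_\nu+\frac\tau3|\nabla f_\tau|.
\]
Multiply by $\rho$, integrate by parts in $\tau$, and apply \eqref{eq:hardy}:
\begin{equation}\label{eq:trace}
 \begin{split}
 \int_{\Omega_+}|D\phi|&\ge\int_M\phi+\int_0^1\tau\int_M\Bigl(\frac13\rho|\nabla f_\tau|-2f_\tau\Bigr)\dd\tau\\
 &\ge\int_M\phi+\frac13\int_0^1\tau\int_Mf_\tau\dd\tau .
 \end{split}
\end{equation}
The same holds for $\Omega_-$. By truncation, a cutoff at the vertex and smooth approximation, \eqref{eq:trace} extends to $|\phi|$ for every $BV$ function $\phi$ on $\Omega_\pm$ with bounded support. The integral over $M$ is then that of the trace.

Let $T$ be a competitor for $C(\Sigma)\cap B_1$. Adding to $T$ the part of the cone outside $B_1$ gives the boundary of $\one_{\Omega_-}+\phi$, where $\phi$ is an integer-valued $BV$ function with compact support. Let $\phi_\pm$ be its traces from $\Omega_\pm$. In a large ball $B$, the mass of this boundary is
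\[
 \int_{\Omega_+}|D\phi|+\int_{\Omega_-}|D\phi|+\int_{M\cap B}|1+\phi_--\phi_+| .
\]
By \eqref{eq:trace} and the triangle inequality, this is at least $|M\cap B|$ plus the last term of \eqref{eq:trace} for each side. Thus the cone minimizes.

If $T$ avoids $B_\delta$, then $\one_{\Omega_-}+\phi$ is constant in $B_\delta$. So $|\phi|\ge1$ on one of the sets $\Omega_\pm\cap B_\delta$. The corresponding extra term is at least $\frac16|\{y\in M:|y|+\rho(y)<\delta\}|$, a positive multiple of $\delta^k$.
\end{proof}

\subsection{A superharmonic majorant of the curvature}
From now on, assume $\Lambda\ge C_0\log k$. Put
\[
 q=\max\{q_0,4,\log k\},\qquad m=q+2 .
\]
By choosing $C_0$ large we make $\Lambda/q$ larger than any given absolute constant. By \eqref{eq:upper}, we may therefore assume $k\ge k_0$ and $m\le\Lambda<k/4$.

We first use stability in the manner of Schoen, Simon and Yau \cite{SSY75}. For $\varphi=|A|^{q/2}$ and $\zeta\in C_c^\infty(M)$, inequality \eqref{eq:simons} gives
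\[
 \Lambda\int_M|A|^2\varphi^2\zeta^2\le\int_M|\nabla(\varphi\zeta)|^2
 \le\int_M\varphi^2|\nabla\zeta|^2+\frac q2\int_M|A|^2\varphi^2\zeta^2 .
\]
Hence
\begin{equation}\label{eq:SSY0}
 \frac\Lambda2\int_M|A|^m\zeta^2\le\int_M|A|^q|\nabla\zeta|^2 .
\end{equation}
Let $H>0$ be smooth on $\R^{k+1}$ with Gaussian decay. Take $\zeta=\sqrt H$, with cutoffs at infinity and at the vertex; the latter is harmless since $m<k$. H\"older's inequality then gives
\begin{equation}\label{eq:SSY}
 \int_M|A|^mH\le(2\Lambda)^{-m/2}\int_M|\nabla\log H|^mH .
\end{equation}
For radial $\zeta$, the optimal constant in \eqref{eq:SSY0} is the Hardy constant $(k-m)^2/4$. So $\Lambda\int_\Sigma|A|^m\le\frac{k^2}2\int_\Sigma|A|^q$, and therefore
\begin{equation}\label{eq:linkLm}
 \frac1{|\Sigma|}\int_\Sigma|A|^m\le\Bigl(\frac{k^2}{2\Lambda}\Bigr)^{m/2}.
\end{equation}

Put $V=q|A|^m$. Let $u$ be the solution of $-\Delta u=V$ on $M$ that is homogeneous of degree $-q$. On the link this equation is
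\begin{equation}\label{eq:u}
 -\Delta_\Sigma u+q(k-m)u=V,
\end{equation}
so $u$ exists, is positive, and is of class $C^2$. We claim that
\begin{equation}\label{eq:sandwich}
 |A|^q\le u\le\int_0^\infty G_\sigma*V\dd\sigma .
\end{equation}
The integral is a multiple of $\int_M|x-y|^{2-k}V(y)\dd y$. It converges because $2<m<k$, and it is homogeneous of degree $-q$. By \eqref{eq:heat} it is a weak supersolution of $-\Delta u=V$, and by \eqref{eq:simons} the function $|A|^q$ is a subsolution. The maximum principle for \eqref{eq:u} proves the claim.

Thus $U=u^{1/q}$ satisfies the hypotheses of Proposition~\ref{prop:rolling}. This first gives a bound for the density.

\begin{lemma}\label{lem:density}
We have $\Theta\le C\sqrt{k/\Lambda}$. In particular, $\Theta\le k$ if $C_0$ is large.
\end{lemma}

\begin{proof}
Integrate \eqref{eq:u} and use \eqref{eq:linkLm}. The mean of $u$ over $\Sigma$ is at most $k\,(k^2/2\Lambda)^{q/2}$. Since $q\ge\log k$, we have $U\le a:=Ck/\sqrt\Lambda$ on at least half of $\Sigma$. The same bound holds on the cone over this half outside $B_1$.

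For $s=1/k$, at least half of the mass of $G_s(y)\dd y$ on each ray lies outside $B_1$. Hence $G_s*\one_{\{U\le a\}}(0)\ge\Theta/4$. Lemma~\ref{lem:tube} gives $\Theta\le4/\omega(a/\sqrt k)\le C\sqrt{k/\Lambda}$.
\end{proof}

\subsection{An isoperimetric inequality at the regularity scale}
We next show that a set of small perimeter contains a point near which the cone is flat. The first step follows Ledoux's proof \cite{Ledoux94} of Buser's inequality \cite{Buser82}. We use the extrinsic Gaussian instead of the heat kernel, so that no Ricci bound is needed.

\begin{lemma}\label{lem:cheeger}
Put $L=14C_1+3$, and let $C_0$ be sufficiently large. For every $t>0$ and every set $E$ of finite perimeter that is relatively compact in $\{t/2<r<2t\}\subset M$,
\[
 \operatorname{Per}(E)\ge\frac Lt\,|E| .
\]
\end{lemma}

\begin{proof}
Suppose that $\operatorname{Per}(E)<L|E|/t$.

\emph{Step 1: Gaussian smoothing retains half of $E$.}
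Let $0\le f\le1$ be smooth and supported in $\{r>t/2\}$, with compact support. Let $\sigma\le t^2/8$. For $y\in\operatorname{supp}f$ we have $N(y,2\sigma)\le2$ by \eqref{eq:r1}. Lemma~\ref{lem:gauss}(ii) and the identity in (iii), with $\lambda=\pm\sigma^{-1/2}$, give
\[
 \int_MG_\sigma(x-y)|\ip{x-y}e|\dd x\le C\sqrt\sigma
\]
for every unit vector $e$. By \eqref{eq:heat},
\[
 \frac{\mathrm d}{\mathrm d\sigma}\int_Mf\,G_\sigma*f
 \ge-\int_M\Bigl\langle\nabla f(y),\int_Mf(x)\nabla_yG_\sigma(x-y)\dd x\Bigr\rangle\dd y
 \ge-\frac C{\sqrt\sigma}\int_M|\nabla f| .
\]
Integrate over $0<\sigma<s$ and let $f$ approximate $\one_E$. For $s=(ct/L)^2$ with $c$ small, the function $F=G_s*\one_E$ then satisfies
\[
 \int_EF\ge|E|-C\sqrt s\operatorname{Per}(E)\ge\tfrac12|E| .
\]
Put $g=F^2$. Since $F\le\Theta$ and $\int_MF\le\Theta|E|$,
\begin{equation}\label{eq:g}
 \int_Eg\ge\tfrac14|E|,\qquad\int_Mg\le\Theta^2|E| .
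\end{equation}

\emph{Step 2: logarithmic gradients.}
H\"older's inequality and Lemma~\ref{lem:gauss}(iii), applied in each direction $e$, give $|DF|^m\le\Theta(Cm/s)^{m/2}F^{m-1}$. Hence
\begin{equation}\label{eq:gradg}
 \int_M|\nabla\log g|^mg\le\Theta^2(Cm/s)^{m/2}|E| .
\end{equation}
Let $H_\sigma=G_\sigma*g$ for $\sigma\ge s$. By \eqref{eq:grad} and Jensen's inequality,
\[
 |D\log H_\sigma|^mH_\sigma(x)\le\int_MG_\sigma(x-y)\,g(y)\Bigl(|\nabla\log g(y)|+\frac{|\ip{y-x}{\nu(y)}|}{2\sigma}\Bigr)^m\dd y .
\]
Differentiating the kernel directly gives the same inequality with $|y-x|/2\sigma$ in the parentheses. Integrate each version over $x\in M$ with $y$ fixed, using Lemma~\ref{lem:gauss}(iii). With \eqref{eq:g} and \eqref{eq:gradg}, we obtain
\[
 \int_M|\nabla\log H_\sigma|^mH_\sigma\le\Theta^3|E|\Bigl(C\min\Bigl\{\frac ms,\frac k\sigma\Bigr\}\Bigr)^{m/2}.
\]
Insert this into \eqref{eq:SSY} and integrate in $\sigma$. The minimum changes at $\sigma=ks/m$, so
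\begin{equation}\label{eq:total}
 \int_s^\infty\int_MH_\sigma V\dd\sigma\le2\Theta^3ks\,|E|\Bigl(\frac{Cm}{\Lambda s}\Bigr)^{m/2}.
\end{equation}

\emph{Step 3: a flat point in $E$.}
Put $s_1=8t^2/\eps$. The ratio $s_1/s>1$ is an absolute constant. By \eqref{eq:sandwich} and Lemma~\ref{lem:gauss}(iv),
\[
 \int_Mg\;G_{s_1}*u\le\Theta\int_{s_1}^\infty\int_MH_\sigma V\dd\sigma .
\]
By Lemma~\ref{lem:density} and the choice of $q$, we have $\Theta^4k\le k^5\le e^{5q}$. This is where the logarithm is used. We may also assume $Cm\le\Lambda$ in \eqref{eq:total}. Then \eqref{eq:g} and \eqref{eq:total} provide a point $x\in E$ with
\[
 G_{s_1}*u(x)\le\Bigl(\frac{Cq}{\Lambda s}\Bigr)^{q/2}.
\]
Fix an absolute constant $b>0$ with $1/\omega(b)\le1+\eps/8$, and put $a=b/\sqrt{s_1}$. Since $u=U^q$,
\[
 G_{s_1}*\one_{\{U>a\}}(x)\le\Bigl(\frac{Cs_1}{b^2s}\cdot\frac q\Lambda\Bigr)^{q/2}\le\frac\eps8
\]
when $C_0$ is large. Lemma~\ref{lem:tube} bounds $G_{s_1}*\one_{\{U\le a\}}(x)$ by $1+\eps/8$. Thus $N(x,s_1)\le1+\eps/4$. By \eqref{eq:r2} we get $r(x)\ge2t$, which contradicts $x\in E$.
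\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $j\in\mathbb Z$, let $\chi_j$ be the piecewise linear function of $r$ that equals $1$ at $2^j$ and vanishes outside $(2^{j-1},2^{j+1})$. Since $r$ is $1$-Lipschitz,
\[
 \sum_j\chi_j=1,\qquad\sum_j2^j\chi_j=r,\qquad\sum_j2^j|\nabla\chi_j|\le3 .
\]
Let $f$ be Lipschitz with compact support in $M$. Lemma~\ref{lem:cheeger} and the coarea formula give
\[
 L\int_M\chi_j|f|\le2^j\int_M|\nabla(\chi_jf)| .
\]
Summing over $j$, we obtain
\[
 \int_Mr|\nabla f|\ge(L-3)\int_M|f|=14C_1\int_M|f| .
\]
By \eqref{eq:r1}, the function $\rho=r/(2C_1)$ satisfies every hypothesis of Lemma~\ref{lem:criterion}.
\end{proof}

\section{Application to integral curvature bounds}\label{sec:applications}

We use Brendle's sharp isoperimetric inequality \cite{Brendle21}. A compact minimal hypersurface $W^k\subset\R^{k+1}$ with boundary satisfies $|\partial W|\ge k\,\omega_k^{1/k}|W|^{(k-1)/k}$, where $\omega_k$ is the volume of the unit ball in $\R^k$.

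\begin{proof}[Proof of Theorem~\ref{thm:B}]
Define $a>0$ by $a^k=|\Sph^{k-1}|^{-1}\int_\Sigma|A|^k$. By homogeneity,
\[
 |\{x\in M:|A(x)|>\lambda\}|=\frac1{k\lambda^k}\int_\Sigma|A|^k=\omega_k(a/\lambda)^k .
\]
So the symmetric decreasing rearrangement of $|A|$ on $\R^k$ is $a/|\xi|$. Let $f\in C_c^\infty(M)$, and let $f^*$ be the rearrangement of $|f|$. Brendle's inequality and the coarea formula give the P\'olya--Szeg\H o inequality $\int_{\R^k}|Df^*|^2\le\int_M|\nabla f|^2$. By the Hardy--Littlewood and Hardy inequalities,
\[
 \int_M|A|^2f^2\le a^2\int_{\R^k}\frac{(f^*)^2}{|\xi|^2}\le\frac{4a^2}{(k-2)^2}\int_M|\nabla f|^2 .
\]
Hence $\Lambda\ge(k-2)^2/(4a^2)\ge C_0\log k$, and Theorem~\ref{thm:A} applies.
\end{proof}

\end{document}
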